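\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}\newcommand{\WW}{\mathbb{W}}
\newcommand{\FF}{\mathbb{F}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bO}{\overline{\OO}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\Ind}{\mathop{\rm Ind}\nolimits}
\makeatletter
\renewcommand\subsection{\@startsection{subsection}{2}{\z@}%
 {-3ex\@plus -1ex}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
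\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\begin{document}
\title{Classification of rational $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We determine all triples $(\fg,f,k)$, with $\fg$ a simple Lie algebra, $f$ a nilpotent element and $k$ a non-critical level, such that the simple $W$-algebra $W_k(\fg,f)$ is strongly rational. The main condition is the equality of two Springer representations.

\section{Introduction}

We call a simple $\frac12\ZZ_+$-graded vertex operator algebra $V$ \emph{strongly rational} if

(a) $V$ is lisse, that is, $\dim V/C_2(V)<\infty$, and

(b) every positive energy $V$-module is completely reducible.

\noindent
Among the Virasoro vertex algebras these conditions select the minimal models, and among the simple affine vertex algebras $V_k(\fg)$ they select the levels $k\in\ZZ_+$. Both families belong to the family of simple $W$-algebras $W_k(\fg,f)$ \cite{KRW,KW1}. Kac and Wakimoto \cite{KW2} posed the problem of finding all its rational members, and proposed as the answer certain ``exceptional'' pairs $(k,f)$ with $k$ admissible.

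At an admissible level the associated variety of $V_k(\fg)$ is the closure of a nilpotent orbit \cite{A2}, and a pair is now called exceptional if $f$ lies in this orbit. All exceptional $W$-algebras are strongly rational, by the work of Arakawa \cite{A3}, Arakawa and van Ekeren \cite{AE}, and McRae \cite{Mc}. However, there are other lisse $W$-algebras \cite{AM}. Some of them are rational \cite{Kw} and some are not \cite{ACKLS}; see \cite{ACK,KW3} for a conjecture on the minimal nilpotent and evidence for it. Moreover, the quantum Hamiltonian reduction of $V_k(\fg)$ is often zero, and then it says nothing about $W_k(\fg,f)$.

In the present paper we solve the classification problem for all $\fg$, all $f$ and all $k\ne-h^\vee$. Let $\kappa=k+h^\vee$. Suppose that $\kappa=p/u>0$ in lowest terms, and for each root $\alpha$ write $2\kappa/(\alpha|\alpha)=p_\alpha/u_\alpha$ in lowest terms. Let $2x$ be the dominant semisimple element of an $s\ell_2$-triple containing $f$. Consider three reflection subgroups of the Weyl group $W$:
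\[
W_\rho=\langle r_\alpha\mid(\rho|\alpha^\vee)\in p_\alpha\ZZ\rangle,\quad
W_{\kappa x}=\langle r_\alpha\mid\alpha(x)\in u_\alpha\ZZ\rangle,\quad
W^0=\langle r_\alpha\mid\alpha(x)=0\rangle .
\]
Let $\epsilon$ be the sign character and $j$ the truncated induction. The vectors $p_\alpha\alpha$ are the roots of a simple Lie algebra $\check\fg$, which is $\fg$ or its Langlands dual. We define nilpotent orbits $\OO_k$ and $\OO_{k,f}$ in $\check\fg$ by their Springer representations:
\begin{equation}\label{eq:orbits}
E_{\OO_k}=j_{W_\rho}^W(\epsilon),\qquad
E_{\OO_{k,f}}=j_{W_{\kappa x}}^W\big(\epsilon\otimes j_{W^0}^{W_{\kappa x}}(\epsilon)\big).
\end{equation}
Our main result (Theorem~\ref{th:main}) is that \emph{$W_k(\fg,f)$ is strongly rational iff $\kappa\in\QQ_{>0}$ and}

(i) \emph{$V_k(\fg)$ is quasi-lisse,}

(ii) $\OO_{k,f}=\OO_k$,

(iii) \emph{the orbit of $f$ is maximal among the nilpotent orbits satisfying $\OO_k\subset\bO_{k,f}$.}

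\noindent
The levels in (i) were listed by Adamovi\'c, Dai and Sun \cite{ADS}, and (ii), (iii) are finite computations in $W$. It follows that at admissible levels only the exceptional pairs are strongly rational, and that each $\fg$ has only finitely many further strongly rational pairs. For $G_2$ there are eleven.

The proof studies one-point functions on the torus. The trace function of $W_k(\fg,f)$ is always a theta-like series, whose coefficients come from inverse Kazhdan--Lusztig polynomials. The geometry of the Springer resolution shows that, in the lisse case, these coefficients can be made periodic if (ii) holds, and that a related series has growing coefficients if (ii) fails. Growth contradicts semisimplicity of the Zhu algebra. In the periodic case a congruence modulo primes excludes pseudo-traces, and a theorem of Wang and Yang \cite{WY} gives rationality. Along the way we prove that the reduction of $V_k(\fg)$ is zero or simple, which is the vacuum case of a conjecture in \cite{KRW,KW2}.

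For simply laced $\fg$, the orbit $\OO_k$ and its two-sided cell were attached to $V_k(\fg)$ by Shan, Yan and Zhao \cite{SYZ1,SYZ2}, and the map $f\mapsto\OO_{k,f}$ is a relative of the covering duality in their conjecture on associated varieties. The use of the $K$-theory of the Springer resolution to compute affine characters comes from Bezrukavnikov, Kac and Krylov \cite{BKK}.

\section{Cells and ideals in the group algebra of a lattice.}

\subsection{Notation.}
We identify the Cartan subalgebra $\fh$ with $\fh^*$ by the form with $(\alpha|\alpha)=2$ for long roots. The weight, root and coroot lattices are $P$, $Q$, $Q^\vee$. Let $\fg=\oplus_j\fg_j$ be the grading by ${\rm ad}\,x$, so that $f\in\fg_{-1}$. Let $\Delta^j$ be the set of roots of $\fg_j$, and put $\pi_0=\prod_{\alpha\in\Delta^0_+}\alpha$. The element $f$ is even in $\fl=\oplus_{j\in\ZZ}\fg_j$; we write $W^{\fl}$ for the Weyl group of $\fl$. We may assume that $\fh^f$ is a Cartan subalgebra of $\fg_0^f$. Unless otherwise stated, $\kappa\in\QQ_{>0}$.

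Let $\check G$ be the adjoint group of $\check\fg$. Its root lattice is $\Gamma=\sum\ZZ p_\alpha\alpha=Q\cap\kappa Q^\vee$. The affine Weyl group $\WW=W\ltimes t_\Gamma$ acts on $\fh_\RR$. The stabilizer of a point $y$ projects isomorphically onto $W_y=\{w\in W\mid wy-y\in\Gamma\}$, in agreement with the notation above. The Springer representation $E_\OO$ (for the trivial local system) occurs once in the polynomials on $\fh$ of degree $b(\OO)$, the dimension of the Springer fiber, and in no lower degree. We identify $E_\OO$ with this copy. Put
\[
\sigma'=j_{W^0}^{W_{\kappa x}}(\epsilon)=\CC W_{\kappa x}\cdot\pi_0,\qquad\sigma=\epsilon\otimes\sigma' .
\]

\begin{lemma}\label{lem:special}
The representation $\sigma$ is special.
\end{lemma}

\begin{proof}
Since $W^0$ is parabolic, $\sigma'$ is special. So is $\sigma$, unless a factor of $\sigma'$ is the Springer representation of $A_4+A_1$ in $E_7$, or of $A_4+A_1$ or $E_6(a_1)+A_1$ in $E_8$ \cite{BV}. Suppose that this happens; then $f\neq0$. If $u=1$, then $W_{\kappa x}=W^\fl$ and $\sigma'$ is the Springer representation of the even element $f\in\fl$. But these three orbits are not even.

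If $u>1$, then $W_{\kappa x}\ne W$. So $\fg=E_8$, the factor is $E_7$, and $\Delta^0\cap E_7$ has type $A_4+A_1$. Thus at least $104$ roots have $\alpha(x)\in u\ZZ\setminus\{0\}$. As $\dim\fg_j$ is non-increasing in $|j|$ for $j\in\ZZ$, at least $104$ roots have $\alpha(x)\equiv1\bmod u$. The roots outside $E_7$ form sets of sizes $56,56,1,1$, on which $\alpha(x)$ is congruent to $a,-a,2a,-2a$ for some $a$. Hence $u=2$, $f$ is even, and $\Delta^0$ has type $A_4+A_1$ or $A_4+2A_1$. This is impossible: the only even orbit of dimension $218$ or $216$ is $E_6$, for which $\Delta^0$ has type $D_4$.
\end{proof}

\subsection{Cells and the Springer resolution.}
Let $c_w=\sum_{v\le w}\epsilon(vw)P_{v,w}(1)\,v$ be the Kazhdan--Lusztig basis of $\CC\WW$, and let $[h:c_w]$ be the coefficient of $c_w$ in $h$. Let $\preceq$ be the preorder generated by: $v\preceq w$ if $[c_sc_v:c_w]\ne0$ for a simple reflection $s$. Its classes are the left cells. Lusztig \cite{L} attached to the two-sided cell of $w$ a nilpotent orbit $\OO_w=\OO_{w^{-1}}$ in $\check\fg$.

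Let $\pi:\tilde{\mathcal N}\to\mathcal N$ be the Springer resolution for $\check\fg$, and let
\[
R=\CC[\Gamma]=\CC\otimes K^{\check G}(\tilde{\mathcal N}),
\]
with the natural action of $\WW$. For a closed invariant set $Z\subset\mathcal N$, the classes of sheaves supported over $Z$ span a $W$-stable ideal $I_Z$ of $R$, and $I_ZI_{Z'}\subset I_{Z\cap Z'}$. Let $\cH_Z$ be the span of the $c_w$ with $\OO_w\subset Z$. Put $\partial\OO=\bO\setminus\OO$.

Let $\Omega$ be the set of elements $z$ that are minimal in $WzW$. For $z\in\Omega$ define a $W$-invariant function on $\Gamma$, or equivalently a functional on $R$, by
\[
g_z(\gamma)=g_z(e^\gamma)=[t_\gamma:c_z].
\]
The next theorem collects known results. For (a) and (b) see \cite{AB,B1}, \cite[\S11]{B2}, \cite{LX}, and the account in \cite{BKK}. For (c) and (d) see \cite{L}.

\begin{theorem}\label{th:cells}
\begin{enumerate}
\item[(a)] $\cH_Z$ is a two-sided ideal and $\cH_Z\cdot1=I_Z$. The elements $c_w\cdot1$ with $w$ minimal in $wW$ form a basis of $R$, and the other $c_w\cdot1$ vanish. The minimal $w$ with a given $\OO_w$ form a left cell.
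\item[(b)] There is a bijection $z\mapsto(\OO_z,V_z)$ from $\Omega$ to the pairs consisting of an orbit and an irreducible representation of the centralizer of a point of it. If $\OO_z\not\subset Z$, then $g_z(I_Z)=0$. If $\OO_z$ is open in $Z$ and $\phi\in I_Z$, then $g_z(\phi)$ is the multiplicity of $V_z$ in $\pi_*\phi|_{\OO_z}$, up to a sign depending only on $z$.
\item[(c)] If $\theta$ is a special representation of $W_y$, then $j_{W_y}^W\theta=E_\OO$ for some $\OO$. The central idempotents of the stabilizer of $y$ that belong to the family of $\theta$ lie in $\cH_{\bO}$.
\item[(d)] If $\OO$ is distinguished, then the left module $\cH_{\bO}/\cH_{\partial\OO}$ is finite-dimensional, $\Gamma$ acts on its composition factors through a finite group, and its radical is annihilated by $\cH_{\bO}$.
\end{enumerate}
\end{theorem}

We recall the reason for the last assertion. The module is the pull-back of a module over the asymptotic algebra of the finite cell, which is semisimple, and the image of $\cH_{\bO}$ in that algebra is a left ideal. So in the pull-back of a simple module, each vector either is killed by $\cH_{\bO}$ or generates the module.

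By (c) and Lemma~\ref{lem:special}, the orbits (\ref{eq:orbits}) are well defined.

\subsection{Completion at the identity.}
Let $\fm$ be the augmentation ideal of $R$. A hat denotes $\fm$-adic completion, so that $\hat R=\CC[[\fh]]$.

\begin{lemma}\label{lem:ideal}
\begin{enumerate}
\item[(a)] The ideal $\hat I_{\bO}$ is generated by $E_\OO$, and $\hat I_{\partial\OO}\subset\fm\hat I_{\bO}$.
\item[(b)] If $z,z'\in\Omega$ and $\OO_z\subset\bO_{z'}$, then $z'\preceq z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The equivariant Borel--Moore homology of $\pi^{-1}\OO$ is a quotient of $\CC[\fh]\otimes E_\OO$, so it is generated over $\CC[\fh]$ by its top degree \cite{Ka}. The classes of the closures of the components of $\pi^{-1}\OO$ span $E_\OO$ in $H^{\check G}_*(\tilde{\mathcal N})=\CC[\fh]$ \cite{H}. By equivariant Riemann--Roch and induction on the orbit, $\hat I_{\bO}$ lies in the ideal generated by the $E_{\OO'}$ with $\OO'\subset\bO$. The structure sheaves of these closures are elements of $I_{\bO}$ whose leading terms span $E_\OO$. By Nakayama's lemma it suffices to show that $E_{\OO'}\subset\CC[\fh]E_\OO$ for $\OO'\subset\partial\OO$.

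Identify the homology of the flag variety with the harmonic polynomials. By the generation statement and parity vanishing, the image of the homology of a Springer fiber over $\OO'$ consists of the derivatives of elements of $E_{\OO'}$. This image contains $E_\OO$, because cycles in fibers over $\OO$ specialize to cycles in fibers over $\OO'$. Hence $\CC[\fh]E_\OO$ is not orthogonal to $E_{\OO'}$. Since $E_{\OO'}$ has multiplicity one in its degree, it lies in $\CC[\fh]E_\OO$.

(b) Let $I$ be the ideal spanned by the $c_w\cdot1$ with $z'\preceq w$. By Theorem~\ref{th:cells}(a), $I+I_{\partial\OO_{z'}}=I_{\bO_{z'}}$. So $\hat I=\hat I_{\bO_{z'}}\supset\hat I_{\bO_z}$ by (a), and therefore $I\cap I_{\bO_z}\not\subset I_{\partial\OO_z}$. Thus $I$ contains a basis vector $c_w\cdot1$ with $\OO_w=\OO_z$, and $w$ is in the left cell of $z$.
\end{proof}

For $\xi\in\fh$ introduce the following elements of $R$:
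\[
\delta=\sum_{w\in W_\rho}\epsilon(w)e^{\rho-w\rho},\qquad
\psi_\xi=\sum_{w\in W_{\kappa x}}\epsilon(w)\pi_0(w\xi)\,e^{w^{-1}\kappa x-\kappa x}.
\]
Let $J$ be the ideal generated by all products $w(\delta)\,w'(\psi_\xi)$ with $w,w'\in W$. From now on
\[
Z=\bO_k\cap\bO_{k,f}.
\]

\begin{lemma}\label{lem:J}
$J\subset I_{\bO_k}I_{\bO_{k,f}}\subset I_Z$ and $\hat J=\hat I_{\bO_k}\hat I_{\bO_{k,f}}$.
\end{lemma}

\begin{proof}
We obtain $\delta$ by applying to $1$ the antisymmetrizer of the stabilizer of $\rho$. We obtain $\psi_\xi$ by applying to $1$ an element of the $\sigma$-block of the group algebra of the stabilizer of $-\kappa x$. So $\delta\in I_{\bO_k}$ and $\psi_\xi\in I_{\bO_{k,f}}$ by Theorem~\ref{th:cells}. By Lemma~\ref{lem:ideal}(a), it remains to see that their terms of degree $b(\OO_k)$ and $b(\OO_{k,f})$, respectively, are not identically zero. For $\delta$ this holds because $\rho$ is regular.

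Let $\varphi$ run over the copy of $\sigma$ in degree $b(\OO_{k,f})$. The pairing of $\varphi$ with the term of $\psi_\xi$ in question is $\sum_w\epsilon(w)\pi_0(w\xi)\varphi(w^{-1}\kappa x)$. The space $\sigma^{W^0}$ is a line, since $\pi_0$ spans the $W^0$-anti-invariants in its degree. By Schur orthogonality it is enough to find $\varphi$ with $\varphi(x)\ne0$. The special representation $\sigma$ has a basis of Goldie rank polynomials \cite{J,BV}. Since $\sigma^{W^0}\neq0$, one of them is anti-invariant under no simple reflection of $W^0$. By the translation principle, its value at a dominant integral weight with stabilizer $W^0$ is a Goldie rank. Hence it does not vanish at $x$.
\end{proof}

Let $\OO$ be an orbit open in $Z$, and let $s$ lie in a maximal compact subgroup of the centralizer of a point $\check e\in\OO$. Put
\begin{equation}\label{eq:gs}
g^s=\sum_{z\in\Omega,\ \OO_z=\OO}\pm\tr(s,V_z)\,g_z ,
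\end{equation}
with the signs of Theorem~\ref{th:cells}(b). The sum is finite at each $\gamma\in\Gamma$. For $\phi\in I_Z$, the number $g^s(\phi)$ is the trace of $s$ on the fiber of $\pi_*\phi|_\OO$ at $\check e$. By an \emph{exponential polynomial} we mean a finite sum of polynomials multiplied by unitary characters.

\begin{proposition}\label{prop:gs}
\begin{enumerate}
\item[(a)] $g^s(\varphi\phi)=\varphi(s)g^s(\phi)$ for $\varphi\in R^W$ and $\phi\in I_Z$. Hence $\gamma\mapsto g^s(e^\gamma\phi)$ is an exponential polynomial, and it is a polynomial if $s=1$.
\item[(b)] $g^s(J)\ne0$ for all $s$ near $1$.
\item[(c)] If $g^1(\fm J)=0$, then $\OO=\OO_k=\OO_{k,f}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) is the projection formula. In particular $g^1$ extends to $\hat I_Z$. Let $\phi$ be the structure sheaf of the closure of a component $Y$ of $\pi^{-1}\OO$, and let $\phi'\in I_{\bO}$. The fiber $Y_{\check e}$ has dimension $b(\OO)$. By Riemann--Roch, $g^1(\phi\phi')$ is the integral over $Y_{\check e}$ of the term of degree $b(\OO)$ of $\phi'$. This term can be any element of $E_\OO$, and the class of $Y_{\check e}$ in the flag variety is a non-zero element of $E_\OO$. So $g^1(\hat I_{\bO}^{\,2})\ne0$.

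By Lemmas~\ref{lem:ideal}(a) and \ref{lem:J}, $\hat I_{\bO}^{\,2}$ lies in $\hat J$, and it lies in $\fm\hat J$ unless the three orbits coincide. This gives (c), and it gives (b) by continuity in $s$.
\end{proof}

\section{Trace functions of $W$-algebras.}

\subsection{Expansion in Fock modules.}
We write $\cW^k$ for the universal $W$-algebra, $\cW_k=W_k(\fg,f)$ for its simple quotient, and $L$ for the conformal vector defined by $x$. Similarly $V^k=V^k(\fg)$ and $V_k=V_k(\fg)$. The trace function of a module $N$ is
\[
\chi_N(a,\tau)=\tr_N\,o(a)\,q^{L_0-c/24},\qquad a\in\cW^k,\quad q=e^{2\pi i\tau},
\]
where $o(a)$ is the zero mode of $a$. Trace functions of irreducible modules are linearly independent.

Let $KL_k$ be the category of graded $\hat\fg$-modules of level $k$ on which $\fg$ acts locally finitely and $t\fg[t]$ acts locally nilpotently. By \cite{A2}, the reduction functor $H$ is exact on $KL_k$, and $H(V^k)=\cW^k$. For finitely generated $X$, we have $H(X)\ne0$ iff the associated variety of $X$ contains $f$. The associated variety of $H(X)$ is the intersection of that of $X$ with the Slodowy slice.

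The Miura map \cite{KW1} is a homomorphism $\mu:\cW^k\to V(\fg_0)\otimes\Phi$. Here $V(\fg_0)$ is an affine vertex algebra and $\Phi$ is the $\beta\gamma$-system on $\fg_{1/2}$. Suppose that $(\nu|\alpha^\vee)$ is a positive integer for all $\alpha\in\Delta^0_+$. Let $U_\nu$ be the irreducible $\fg_0$-module with highest weight $\nu+\kappa x-\rho$, and let $\cF(\nu)$ be the tensor product of the $V(\fg_0)$-module induced from $U_\nu$ with $\Phi$. Its trace function over $\cW^k$ is
\[
F(\nu;a,\tau)=q^{|\nu|^2/2\kappa-c_0/24}\sum_{n\in\frac12\ZZ_+}P_n(\nu;a)q^n,\qquad
c_0=\dim\fg_0-\tfrac12\dim\fg_{1/2}.
\]
Each $P_n$ is the trace on $U_\nu$ of a fixed element of $U(\fg_0)$, hence a $W^0$-anti-invariant polynomial in $\nu$. This defines $F(\nu)$ for all $\nu\in\fh$. For a $W$-anti-invariant function $m$ on $P$, extended by zero, put
\[
\chi[m]=|W^0|^{-1}\sum_\nu m(\nu+\kappa x)F(\nu).
\]
We call $m$ the \emph{numerator} of $X\in KL_k$ if ${\rm ch}\,X=\sum_\lambda m(\lambda+\rho)\,{\rm ch}\,V^k(\lambda)$, where the $V^k(\lambda)$ are the Weyl modules.

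\begin{lemma}\label{lem:fock}
If $X$ has numerator $m$, then $\chi_{H(X)}=\chi[m]$.
\end{lemma}

\begin{proof}
Let $X=V^k(\lambda)$, and let $h_\lambda=(\lambda|\lambda+2\rho)/2\kappa$. As in \cite{KW1}, the BRST complex is quasi-isomorphic to its subcomplex freely generated from the top of $X$ by the modified currents of $\fg_{\le0}$, the ghosts $\varphi^\alpha$ and $\Phi$. This subcomplex has finite-dimensional weight spaces, with weights in
\begin{equation}\label{eq:weights}
h_\lambda-(\lambda|x)+\tfrac12\ZZ_+ .
\end{equation}
The algebra $\cW^k$ acts on it through the currents and $\Phi$. Terms involving $\fg_{<0}$ lower the eigenvalue of the current $x$, so $a$ and $\mu(a)$ have the same supertrace. The latter depends only on the class of the complex as a $V(\fg_0)\otimes\Phi$-module, which is determined by its Euler character. In this character the currents of $\fg_{<0}$ cancel all but the lowest modes of the ghosts. By Weyl's formula the class is $\sum\epsilon(w)[\cF(w(\lambda+\rho)-\kappa x)]$, summed over minimal representatives of $W^0\backslash W$.

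The general case follows by exactness, since the weights (\ref{eq:weights}) tend to infinity with $\lambda$.
\end{proof}

\subsection{The Zhu algebra and a Weyl group symmetry.}
Let $A$ be the Zhu algebra of $\cW^k$ for untwisted modules. It is the finite $W$-algebra of $(\fl,f)$ \cite{G}, and $\mu$ induces the injective finite Miura map $A\to U(\fg_0)$. For an $A$-module $E$, let $M(E)$ be the universal positive energy module with top $E$.

\begin{lemma}\label{lem:verma}
There are linear maps $T_n:\cW^k\to A$, with $T_0$ the canonical surjection, such that for finite-dimensional $E$ the trace of $o(a)$ in degree $n$ of $M(E)$ is $\tr_ET_n(a)$. Moreover $P_n(\nu;a)=\tr_{U_\nu}T_n(a)$.
\end{lemma}

\begin{proof}
Let $B^i$ be free generators of $\cW^k$, of weights $d_i$. The ordered monomials $b_1,b_2,\dots$ of degree $n$ in their negative modes span the degree $n$ part of $M(A)$ as a right $A$-module. We claim that, for given $\nu$ and all but finitely many $s$, the degree $n$ part of $\cF(\nu+sx)$ is $\oplus_j\,b_j\otimes U_{\nu+sx}$.

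Replacing $\nu$ by $\nu+sx$ adds $s(x|h)z^{-1}$ to each central current $h(z)$ of $\fg_0$. As $s\to\infty$, a negative mode of $s^{1-\lceil d_i\rceil}\mu(B^i)$ tends to a mode of a field $C^i$. If $d_i\notin\ZZ$, then $C^i$ is a generator of $\Phi$. If $d_i\in\ZZ$, then $C^i$ is a current of $\fg_0$ plus a term quadratic in $\Phi$. The linear parts of the $C^i$ give the differential at $f+x$ of the classical Miura map
\[
f+\fg_{-1/2}+\fg_0\longrightarrow(f+\fg_{\ge-1/2})/\exp(\fg_{>0}).
\]
This differential is bijective. Indeed, the dimensions agree, and for $0\ne y\in\fg_{>0}$ the highest component of $[y,f+x]$ has positive degree. So in the limit the monomials give a basis, as one sees by filtering by the number of currents. The claim follows.

Since $A\to U(\fg_0)$ is injective, the claim shows that the $b_j$ are free over $A$. Let $T_n(a)$ be the sum of the diagonal entries of the matrix of $o(a)$ in this basis. The formula for $P_n$ holds on a Zariski dense set of $\nu$, hence for all $\nu$.
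\end{proof}

\begin{lemma}\label{lem:weyl}
\begin{enumerate}
\item[(a)] The center of $A$ is $\CC[\fh]^{W^\fl}$, acting on $U_\nu$ by evaluation at $\nu$.
\item[(b)] All constituents of the $W_{\kappa x}$-module generated by a polynomial $P_n(\,\cdot\,;a)$ lie in the family of $\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whittaker coinvariants give an exact functor from the parabolic category $\mathcal O$ of $(\fl,\fl\cap\fg_{\le0})$ to finite-dimensional $A$-modules. It kills the modules of non-maximal Gelfand--Kirillov dimension \cite{Ma,A1}. It sends the generalized Verma module with infinitesimal character $\nu+\zeta$ to $U_\nu$, for a constant $\zeta$. The center of $A$ is that of $U(\fl)$ \cite{P}. It contains the class $[L]$, which acts on $U_\nu$ by $|\nu|^2/2\kappa$ plus a constant. So $\zeta$ is $W^\fl$-invariant, and we may take $\zeta=0$. This proves (a).

A regular $\lambda\in P-\kappa x$ has integral Weyl group $W_{\kappa x}$ in $\fl$. Under coherent continuation, the Grothendieck group of the parabolic block of $\lambda$ is $\Ind_{W^0}^{W_{\kappa x}}\epsilon$. The modules of non-maximal Gelfand--Kirillov dimension span a subrepresentation independent of $\lambda$, and the quotient is a cell representation \cite{J,BV}. Send the generalized Verma module with parameter $w\lambda$ to the polynomial $\lambda\mapsto\tr_{U_{w\lambda}}T_n(a)$. This map is equivariant, and it factors through the cell representation because the weights $\lambda$ are Zariski dense. Taking $n=0$ and $a$ the vacuum, we see that the cell representation contains $\sigma'$. This proves (b).
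\end{proof}

Let $\sum_wa_ww\in\CC W_{\kappa x}$ be the sum of the central idempotents of the family of $\sigma'$. It fixes $F$ by Lemma~\ref{lem:weyl}(b). Therefore
\begin{equation}\label{eq:tilde}
\chi[m]=|W^0|^{-1}\sum_\nu\tilde m(\nu)F(\nu),\qquad\text{where}\quad
\tilde m(\nu)=\sum_{w\in W_{\kappa x}}a_w\,m(w\nu+\kappa x).
\end{equation}
For $\xi\in\fh$ we also put
\[
m_\xi(\nu)=\sum_{w\in W_{\kappa x}}\pi_0(w\xi)\,m(w\nu+\kappa x)=\sum_{w\in W_{\kappa x}}\pi_0(w\xi)\,\tilde m(w\nu).
\]

\subsection{Modular transformations.}\label{sec:modular}
We need two variants of $F$. The first, $F^-$, is obtained by multiplying $P_n$ by $(-1)^{2n}$.

For the second, note that $f$ is distinguished, hence even, in the Levi subalgebra centralizing $\fh^f$. So no root in $\Delta^{1/2}$ vanishes on $\fh^f$, and there is $x'\in\fh^f$ such that $\alpha(x+x')\in\ZZ$ for all roots $\alpha$. We regard $\fh^f$ as a space of currents in $\cW^k$. The conformal vector $L^R=L+\partial x'$ gives integer weights to $\cW^k$ and to $\Phi$. Let $\Phi^R$ be the $\Phi$-module generated by a vector killed by the positive modes for this grading, and by the zero modes of positive weight for a generic real element of $\fh^f$. Let $\cF^R(\nu)$ be $\cF(\nu+\kappa x')$ with $\Phi$ replaced by $\Phi^R$. Its joint weight spaces for $L_0^R$ and $\fh^f$ are finite-dimensional. For $y\in\fh^f$ put
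\[
F^R(\nu;a,y,\tau)=\tr_{\cF^R(\nu)}\,o(a)\,e^{2\pi iy_0}q^{L^R_0-c^R/24},
\]
continued meromorphically in $y$ and extended to all $\nu$ as before.

\begin{lemma}\label{lem:S}
Let $a$ have weight $d$ for Zhu's operator $L[0]$, respectively $L^R[0]$. Then
\begin{align*}
F^-(\nu;a,-1/\tau)&=C\,\tau^d\int_{\fh_\RR}e^{-2\pi i(\nu|\nu')/\kappa}F^-(\nu';a,\tau)\,d\nu',\\
F^R(\nu;a,y/\tau,-1/\tau)&=C'\tau^d\int_{\fh_\RR}e^{-2\pi i(\nu|\nu')/\kappa}F^R(\nu';\mathsf D(y,\tau)a,y,\tau)\,d\nu'.
\end{align*}
Here $C,C'$ are non-zero constants, and $\mathsf D(y,\tau)$ is an invertible operator on $\cW^k$, holomorphic in $(y,\tau)$, with $\mathsf D(0,\tau)=1$.
\end{lemma}

\begin{proof}
This is a free field computation. Embed $V(\fg_0)$ by the Wakimoto map in the tensor product of the Heisenberg algebra of $\fh$ at level $\kappa$ with a $\beta\gamma$-system. The zero modes of the Heisenberg currents of Zhu weight one act by $\nu$. Insert in the trace the exponential of a generic Cartan current of $V(\fg_0)$. Then the trace over the induced module is the alternating sum over $W^0$ of traces over Wakimoto modules.

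By Wick's theorem, each free field trace is the character times a sum of products of contractions. For the Heisenberg algebra these are linear functions of $\nu$ and Laurent coefficients of $\wp(w)+G_2$. For a $\beta\gamma$-pair they are Laurent coefficients in $w$ of $\vartheta_1'(0)\vartheta(w+s)/\vartheta_1(w)\vartheta(s)$, and the character is a constant times $\eta/\vartheta(s)$. Here $\vartheta=\vartheta_3$ and $s=0$ for the pairs of $\Phi$ in $F^-$. In all other cases $\vartheta=\vartheta_1$ and $s$ is the inserted charge.

The classical transformation laws of these functions, and the Gaussian integral, give the stated formulas for free fields (cf.\ \cite{Z}). In them $\mathsf D$ is a scalar factor times $\exp(y[1]/\tau)$, where $y$ is the inserted current. This operator preserves $V(\fg_0)\otimes\Phi$. So we can sum over $W^0$ and let the auxiliary current tend to zero.
\end{proof}

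\subsection{A necessary condition for rationality.}

\begin{proposition}\label{prop:nec}
Suppose that $m$ is supported on $\rho+Q$ and that $\tilde m$ is an exponential polynomial on each coset of $\Gamma$.
\begin{enumerate}
\item[(a)] If $\chi[m]=0$, then all $m_\xi$ vanish.
\item[(b)] Suppose that $\chi[m]$ vanishes on the maximal ideal of $\cW^k$, and that the Zhu algebra of $\cW_k$ is finite-dimensional and semisimple. Then all $m_\xi$ are bounded.
\end{enumerate}
\end{proposition}

\begin{proof}
Replacing $\tau$ by $\tau+1$ turns (\ref{eq:tilde}) into a multiple of $\sum\varepsilon(\nu)\tilde m(\nu)F^-(\nu)$, where $\varepsilon(\nu)=e^{\pi i|\nu|^2/\kappa}$. The function $\varepsilon$ is $W$-invariant, and it is periodic on a rational lattice containing the support of $\tilde m$. By Lemma~\ref{lem:S}, the transform of this sum under $\tau\mapsto-1/\tau$ is a multiple of $\langle\Xi,F^-\rangle$, where $\Xi$ is the Fourier transform of the measure $\varepsilon\tilde m$. The distribution $\Xi$ is periodic under a $W$-stable lattice, and it is supported on finitely many cosets of that lattice.

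Let $\Xi_j$ be the part of $\Xi$ on the sphere $|\nu|^2=2\kappa j$. Define a symmetric functional on $A$ by $t_j(b)=\langle\Xi_j,\tr_{U_\nu}b\rangle$. By Lemma~\ref{lem:verma},
\[
\langle\Xi,F^-\rangle=\sum_j\Ind(t_j),\qquad\text{where}\quad
\Ind(t)(a)=\sum_n(-1)^{2n}\,t\big(q^{[L]+n-c/24}\,T_n(a)\big).
\]
This is a series in $q$ with coefficients polynomial in $\tau$. The constant term of the leading coefficient of $\Ind(t_j)$ is $t_j\circ T_0$. So in case (a) all $t_j$ vanish.

In case (b), the first non-zero $t_j$ factors through the Zhu algebra of $\cW_k$, so it is a combination of irreducible characters of that algebra. Subtract the corresponding signed trace functions of irreducible $\cW_k$-modules. They vanish on the maximal ideal. By expansion in the modules $M(E)$, they are themselves sums of terms $\Ind(t)$ with $t$ a virtual character. By induction, every $t_j$ is a combination of characters of finite-dimensional $A$-modules.

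Now restrict $t_j$ to the center $\CC[\fh]^{W^\fl}$. There it is a multiple of $b\mapsto\langle\Xi_j,b\pi_0\rangle$, whereas a character restricts to a sum of evaluations. Invariant polynomials have arbitrary jets at a regular point. Hence the distribution $\sum_{w\in W^\fl}\pi_0(w\nu)\,\Xi(w\nu)$ is zero in case (a), and of order zero in case (b), at all regular points.

Translate any given point by vectors $\xi$ of the period lattice that make it regular. These $\xi$ are Zariski dense. So the same conclusion holds for $\sum_w\pi_0(w\nu+w\xi)\,\Xi(w\nu)$, at every point and for all $\xi\in\fh$. Take the top degree in $\xi$ and transform back. We find that $\sum_{w\in W^\fl}\pi_0(w\xi)\,\tilde m(w\nu)$ is zero, respectively bounded.

Finally, if $\nu\in\rho-\kappa x+Q$, then $w\in W^\fl$ contributes to this sum only if $w\kappa x-\kappa x\in Q\cap\kappa Q^\vee=\Gamma$. So the sum is $m_\xi(\nu)$.
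\end{proof}

\subsection{A sufficient condition for rationality.}
We use the following converse of Zhu's theorem, which was conjectured by Dong and Ren.

\begin{theorem}[{\cite[Theorem 6.22]{WY}}]\label{th:WY}
Let $V$ be a simple lisse vertex operator algebra, $\ZZ$-graded and lower truncated. Suppose that there are irreducible modules $M_j$ and constants $s_j$ such that $\chi_V(a,-1/\tau)=\tau^d\sum_js_j\chi_{M_j}(a,\tau)$ for all $d$ and all $a$ of $L[0]$-weight $d$. Then every positive energy $V$-module is completely reducible.
\end{theorem}

The congruence argument in the next proof is modeled on Zalesskii's argument for traces of idempotents in group algebras.

\begin{proposition}\label{prop:suf}
Suppose that $\cW_k$ is lisse and $\chi_{\cW_k}=\chi[m]$, where $\tilde m$ is invariant under a subgroup of finite index in $\Gamma$. Then $\cW_k$ is strongly rational.
\end{proposition}

\begin{proof}
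\emph{Step 1.} By the spanning set theorem \cite{Bu}, the $\fh^f$-weights in degree $n$ of a finitely generated positive energy $\cW_k$-module are $O(\sqrt n)$. So $V=(\cW_k,L^R)$ is a lower truncated $\ZZ$-graded vertex operator algebra, and each such module has positive energy for $V$. It suffices to verify the hypothesis of Theorem~\ref{th:WY} for $V$.

By linear independence of trace functions, (\ref{eq:tilde}) is an identity of virtual modules. So it persists after inserting $e^{2\pi iy_0}$. By the bound on weights, its left-hand side is then an entire function of $y$. Substitute $y-\tau x'$ for $y$. By the Wick formulas, the $L^R$-traces over $\Phi$ and over $\Phi^R$ are the same meromorphic function up to sign. Hence the trace function of $V$, with $e^{2\pi iy_0}$ inserted, is a multiple of $\sum\tilde m(\nu+\kappa x')F^R(\nu)$.

Apply Lemma~\ref{lem:S} and Poisson summation. We obtain a function $n(\nu)$, supported on a lattice in $\fh_\QQ$, such that
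\[
G(a,y,\tau)=\sum_\nu n(\nu)F^R(\nu;a,y,\tau)
\]
is holomorphic in $y$ and $G(a,0,\tau)=\tau^{-d}\chi_V(a,-1/\tau)$. The coefficient of a power of $q$ in $G$ is a rational function, without poles, of fractional powers of $e^{2\pi iy}$. So it is a Laurent polynomial, and it equals its expansion by $\fh^f$-weights. Thus each coefficient of $G(a,0,\tau)$ is a sum, finite for each $a$, of terms $n(\nu)t_\nu(a)$. Here $\nu$ runs over finitely many rational points, and $t_\nu(a)$ is the polynomial in $\nu$ that gives the trace of $o(a)$ on a fixed joint weight space of $\cF^R(\nu)$, with weights measured from the generating subspace.

\emph{Step 2.} Fix $a\in\cW^k$ of $\fh^f$-weight zero and an integer $N$. Let $a^i$ be the $i$-th power of $a$ for the product $*_N$ of \cite{DLM}, taken with respect to $L^R$. Then $o(a^i)=o(a)^i$ in degrees $\le N$ of any positive energy module.

Call a functional $t$ \emph{good} if there is a finitely generated ring $\mathsf S\subset\CC$, containing all $t(a^i)$, such that for every prime $\mathsf p$ and every homomorphism $\mathsf S\to\FF_{\mathsf p}$ the elements $t(a^{\mathsf p})$ and $t(a)$ have the same image. Good functionals form a vector space. A trace on a finite-dimensional weight space of degree $\le N$ is good, because $\tr B^{\mathsf p}=\tr B$ for a matrix $B$ over $\FF_{\mathsf p}$. Moreover,
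\begin{equation}\label{eq:good}
\text{if $t$ is good and $t(a^i)=0$ for $i\gg0$, then $t(a)=0$.}
\end{equation}
Indeed, otherwise $\mathsf S[1/t(a)]$ would map to $\FF_{\mathsf p}$ for arbitrarily large $\mathsf p$, and this contradicts the congruence.

We claim that $t_\nu$ is good for rational $\nu$, with one ring $\mathsf S$ for all joint weight spaces of degree $\le N$. In these degrees $o(a)$ is a matrix over the tensor product of $U(\fg_0)$ with the Weyl algebra of zero modes. Choose $\mathsf S$ to contain its coefficients. Using admissible lattices, we get the required congruence whenever the highest weight $\lambda=\nu+\kappa(x+x')-\rho$ lies in $P_+$. The polynomials $t_\nu(a^i)$ are $\mathsf S$-valued on $P_+$, so they are $\mathsf S$-linear combinations of products of binomial coefficients in the coordinates of $\lambda$. Now let $\lambda$ be rational, and invert its denominator in $\mathsf S$. The values at $\lambda$ then lie in $\mathsf S$. Modulo $\mathsf p$, the values for $i=1,\mathsf p$ agree with those at any point of $P_+$ that is $\mathsf p$-adically close enough to $\lambda$. This proves the claim. So each coefficient of $G(\,\cdot\,,0,\tau)$ is good for large $N$.

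\emph{Step 3.} Let $G'$ be $G(\,\cdot\,,0,\tau)$ minus a combination of trace functions of irreducible $V$-modules, and suppose that $G'\ne0$. It is a genus one conformal block of $V$. So its leading coefficient $t$ is a symmetric functional on the finite-dimensional Zhu algebra of $V$ \cite{Z}. It vanishes on non-zero $\fh^f$-weights. By Step 2 and (\ref{eq:good}), it vanishes on the weight zero part of the radical. Hence $t$ is a combination of irreducible characters, and we can subtract the corresponding trace functions from $G'$. This raises the leading exponent. There are finitely many irreducible modules, so after finitely many steps $G'=0$.
\end{proof}

\section{The simple quotient $W_k(\fg,f)$.}

\subsection{Reduction of the dual vacuum module.}
In this subsection $\kappa$ is any non-zero complex number. We write $X^\vee$ for the dual of $X$ in the category $\mathcal O$. For $X=V^k$ it is isomorphic to the contragredient module.

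\begin{proposition}\label{prop:dual}
The weight zero subspace of $H((V^k)^\vee)$ is a line, and it is contained in every non-zero $\cW^k$-submodule.
\end{proposition}

\begin{proof}
Let $\cD$ be the algebra of chiral differential operators on the simply connected group of $\fg$. It has commuting actions of $\hat\fg$ at levels $k$ and $-k-2h^\vee$, and the $\fg[t]$-invariants of the second action form $V^k$. Its reduction $\cD_f=H(\cD)$ by the first action is the equivariant $W$-algebra. It is simple, and its conformal vector is $L+L'$, where $L'$ is the Sugawara vector of the second action \cite[\S\S5--6]{A4}. Let a bar denote $\fg[t^{-1}]$-coinvariants for the second action. By exactness, $\cD_f^{\fg[t]}=\cW^k$ and $\bar\cD_f=H(\bar\cD)$.

The module $\cD$ is filtered by Weyl modules $V^k(\lambda)$ placed in degrees $n\ge0$, finitely many for each pair $(\lambda,n)$. On the reduction of such a module, $L_0$ has the eigenvalues (\ref{eq:weights}) and $L'_0=n-h_\lambda$. So for any $\kappa\ne0$ the joint generalized eigenspaces of $L_0$ and $L_0'$ in $\cD_f$ are finite-dimensional.

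Suppose that $\theta\ne0$ is a functional on $\bar\cD_f$ with $\theta\circ L_n=0$ for $n\le1$. By the Sugawara formula, the same holds for $L'_n$. Put
\[
(a,b)=\theta\big(Y(e^{L_1+L'_1}e^{\pi i(L_0+L'_0)}a,1)\,b\big),\qquad a,b\in\cD_f .
\]
As in \cite{Li}, the commutator formula shows that $L_n$, $L'_n$ and the modes $y_n$ of the second action are adjoint to $L_{-n}$, $L'_{-n}$ and $-y_{-n}$. If $b\ne0$, the vectors $a_{(n)}b$ span $\cD_f$ by simplicity. So the form is perfect on each joint eigenspace. It therefore induces a perfect pairing of the invariants $\cW^k$ with the coinvariants $\bar\cD_f$. In particular, $\theta$ is non-zero on every non-zero $\cW^k$-submodule of $\bar\cD_f$.

For $f=0$, take for $\theta$ the Haar integral on the weight zero part of $\cD$. This gives $\bar\cD\cong(V^k)^\vee$. So $\bar\cD_f=H((V^k)^\vee)$ for every $f$.

Let $K$ be the centralizer of the $s\ell_2$-triple in ${\rm Aut}\,\fg$. Then $\bar\cD_f\cong\cW^k$ as graded $K$-modules. For $\kappa\in\QQ_{>0}$ this follows from the Jantzen filtration of $V^k$, whose quotients are self-dual. For other $\kappa$, the module $V^k$ is simple \cite{GK}. Let $\theta$ be the projection to the weight zero line. Then $\theta\circ L_n=0$ for $n\le0$, and $\theta\circ L_1$ is a $K$-invariant functional on the weight one space $\fg_0^f$. This functional is zero, because $K$ contains an element acting by $-1$ on $\fh^f$: compose the Chevalley involution with a suitable element of the Levi subgroup centralizing $\fh^f$. So $\theta$ has the required properties.
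\end{proof}

Since $H(V_k)$ is a quotient of $\cW^k$ and a submodule of $H((V^k)^\vee)$, we obtain:

\begin{corollary}\label{cor:simple}
$H(V_k)$ is zero or $\cW_k$. If $\kappa\notin\QQ_{>0}$, then $\cW_k=\cW^k$, which is not lisse.
\end{corollary}

\subsection{The trace function of $W_k(\fg,f)$.}
Let again $\kappa\in\QQ_{>0}$. As in \cite{KW2}, the vacuum weight is written $kD$. Its integral Weyl group is $\WW$. Choose $k'\in k+\ZZ_+$ so large that $k'D$ is admissible. It has the same integral Weyl group. Write $L(w)$ for the irreducible module with highest weight $w.k'D$. The affine Weyl group acts on characters by $w[M(\lambda)]=[M(w.\lambda)]$, where $M(\lambda)$ is the Verma module. By \cite{KT},
\begin{equation}\label{eq:KT}
[L(w)]=\sum_{v\in\WW}\epsilon(vw)\,[v:c_w]\,[M(v.k'D)].
\end{equation}
It follows that the composition factors of $V^{k'}$ are among the $L(z)$ with $z\in\Omega$, and that $[L(z)]=\epsilon(z)\sum_\gamma g_z(\gamma)\,t_\gamma[V^{k'}]$.

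\begin{lemma}\label{lem:Theta}
There is an exact functor $\Theta$ from the block of $k'D$ to the block of $kD$ that commutes with direct limits and with the action of $\WW$ on characters, and satisfies $\Theta V^{k'}=V^k$ and $\Theta((V^{k'})^\vee)=(V^k)^\vee$.
\end{lemma}

\begin{proof}
Let $\kappa'=k'+h^\vee$, and choose $N\equiv1\bmod u$ with $N\kappa>\kappa'$. Define $\lambda$ by $\lambda+\hat\rho=N(kD+\hat\rho)$. Then $\Lambda=\lambda-k'D$ is an extremal weight of an irreducible integrable module $\mathsf L$. Let $\Theta_1$ be tensoring with $\mathsf L$, followed by projection to the block of $\lambda$. It is exact and commutes with duality and with $\WW$.

The module $\Theta_1V^{k'}$ is filtered by Weyl modules with highest weights $w.\lambda$, where $w.\lambda-k'D$ is a weight of $\mathsf L$. The norm of this weight is at most that of $\Lambda$, which means that
\[
|w\rho/\kappa-\rho/\kappa'|\le|\rho/\kappa-\rho/\kappa'| .
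\]
Here $w\rho\in\rho+P_+$ and $\kappa'\ge\kappa$, so $w\rho=\rho$. Thus $\Theta_1V^{k'}$ is the Weyl module with highest weight $\lambda$.

The blocks of $\lambda$ and $kD$ have the same integral Weyl group and the same stabilizers. So they are equivalent, with $M(w.\lambda)$ corresponding to $M(w.kD)$ \cite{F}. Let $\Theta$ be the composite. A Weyl module and its dual are determined by their composition factors and their simple head, respectively their simple essential socle. Hence the equivalence preserves them.
\end{proof}

For a $W$-invariant function $g$ on $\Gamma$, extended by zero, put $m^g(\lambda)=\sum_{w\in W}\epsilon(w)g(\lambda-w\rho)$. By Lemma~\ref{lem:Theta}, the numerator of $\Theta L(z)$ is $\pm m^{g_z}$. The functions $\tilde m^g$ and $m^g_\xi$ are supported at the points $\nu=\gamma+w\rho-\kappa x$ with $\gamma\in\Gamma$ and $w\in W$. There
\begin{equation}\label{eq:mg}
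\tilde m^g(\nu)=\epsilon(w)\,g\big(e^\gamma w(\delta)\psi\big),\qquad
m^g_\xi(\nu)=\epsilon(w)\,g\big(e^\gamma w(\delta)\psi_\xi\big),
\end{equation}
where $\psi=\sum_va_v\epsilon(v)e^{v^{-1}\kappa x-\kappa x}$. By Theorem~\ref{th:cells}(c), $\psi\in I_{\bO_{k,f}}$. So $\chi[m^g]$ depends only on the restriction of $g$ to $I_Z$.

\begin{lemma}\label{lem:twist}
Let $V$ be a quotient of $V^k$ and $X$ an irreducible highest weight $V$-module. For $w$ in the affine Weyl group of $\hat\fg$, the class $w[X]$ is a combination of irreducible $V$-modules.
\end{lemma}

\begin{proof}
It suffices to treat a simple reflection $r_i$. If the Chevalley generator $f_i$ is locally nilpotent on $X$, then $r_i[X]=-[X]$. Otherwise $f_i$ is injective, and $r_i[X]$ is the character of $X[f_i^{-1}]/X$, twisted by a lift of $r_i$. The modes of the ideal defining $V$ span an integrable module for the adjoint action of $\hat\fg$. So they annihilate both the localization and its twist.
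\end{proof}

\begin{proposition}\label{prop:quot}
There are a quotient $V$ of $V^k$ and an orbit $\OO$, open in $Z$, with the following properties: $H(V)=\cW_k$, and for every $z'\in\Omega$ with $\OO_{z'}=\OO$ the composition factors of $\Theta L(z')$ are $V$-modules.
\end{proposition}

\begin{proof}
Let $\Psi=H\circ\Theta$. Let $X$ be the quotient of $V^{k'}$ by the sum of all submodules whose image under $\Psi$ misses the vacuum. Then $\Psi X$ is a non-zero quotient of $\cW^k$, and $\Psi X'=\Psi X$ for every non-zero submodule $X'\subset X$. By (\ref{eq:weights}), all such $X'$ meet a fixed finite-dimensional subspace of $X$. So $X$ has a simple submodule $L(z)$ with $z\in\Omega$, and $\Psi(X/L(z))=0$.

The dual of $X/L(z)$ has the same composition factors, so it too is killed by $\Psi$. Therefore
\[
\Psi X\cong\Psi L(z)\cong\Psi(X^\vee)\subset H((V^k)^\vee).
\]
By Proposition~\ref{prop:dual}, $\Psi X=\cW_k$. Put $V=\Theta X$. Since $\chi[m^{g_z}]=\pm\chi_{\cW_k}\ne0$, we have $g_z(I_Z)\ne0$, and so $\OO_z\subset Z$. Let $\OO$ be an orbit open in $Z$ with $\OO_z\subset\bO$.

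If $\OO_{z'}=\OO$, then $z'\preceq z$ by Lemma~\ref{lem:ideal}(b). By (\ref{eq:KT}) and the positivity of the Kazhdan--Lusztig basis, for a simple reflection $s\in\WW$ the class $(1+s)[L(w)]$ is a positive combination of the $[L(v)]$ with $[c_sc_v:c_w]\ne0$. Apply $\Theta$ and Lemma~\ref{lem:twist}. If all composition factors of $\Theta L(w)$ are $V$-modules, then the same holds for these $\Theta L(v)$. Starting from $w=z$, we reach $z'$.
\end{proof}

\subsection{The reduction of $V_k(\fg)$.}

\begin{proposition}\label{prop:Vk}
\begin{enumerate}
\item[(a)] $H(V_k)\ne0$ iff $\OO_k\subset\bO_{k,f}$.
\item[(b)] Let $m$ be the numerator of $V_k$. If $\OO_{k,f}=\OO_k$ and this orbit is distinguished, then $\tilde m$ is invariant under a subgroup of finite index in $\Gamma$.
\item[(c)] If $H(V_k)$ is non-zero and lisse, then $V_k$ is quasi-lisse.
\end{enumerate}
\end{proposition}

\begin{proof}
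Write $\rho=v_0\rho_0$, with $\rho_0$ in the closed fundamental alcove of $\WW$ and $v_0$ of maximal length. Let $c\in\cH_{\bO_k}$ be the antisymmetrizer of the stabilizer of $\rho_0$. By \cite{KT}, $m$ is supported on $\WW\rho_0$ and $m(v\rho_0)=\pm\epsilon(v)[vc:c_{v_0}]$. Hence
\begin{equation}\label{eq:Vk}
\tilde m(v\rho_0-\kappa x)=\pm\epsilon(v)\,[\mathsf e\,v\,c:c_{v_0}],
\end{equation}
where $\mathsf e\in\cH_{\bO_{k,f}}$ is the idempotent of the family of $\sigma$ for the stabilizer of $\kappa x$.

We claim that $\OO_{v_0}=\OO_k$. Since $c_{v_0}\in\CC\WW c$, we have $\OO_{v_0}\subset\bO_k$. Since $v_0$ is minimal in $Wv_0$, the element $c_{v_0^{-1}}\cdot1$ is non-zero. It is a combination of the elements $c\,v^{-1}\cdot1$ with $v\le v_0$. Such an element vanishes unless $v\rho_0$ is $W$-regular. As $|v\rho_0|\le|\rho|$, regularity forces $v\rho_0\in W\rho$. So $c_{v_0^{-1}}\cdot1$ is a non-zero multiple of $v_0^{-1}\delta$, which vanishes to order exactly $b(\OO_k)$. By Lemma~\ref{lem:ideal}(a) it does not lie in $I_{\partial\OO_k}$. This proves the claim.

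(a) If $\OO_k\not\subset\bO_{k,f}$, then (\ref{eq:Vk}) vanishes, and so $H(V_k)=0$. Otherwise $Z=\bO_k$. Take $g=g^1$ for $\OO=\OO_k$. Then $\chi[m^g]\ne0$ by (\ref{eq:mg}) and Propositions~\ref{prop:gs} and \ref{prop:nec}(a). So $H(\Theta L(z'))\ne0$ for some $z'$ with $\OO_{z'}=\OO_k$. Now apply Proposition~\ref{prop:quot} to the nilpotent element $0$, for which $\OO_{k,0}$ is the principal orbit. It shows that the composition factors of $\Theta L(z')$ are $V_k$-modules. Hence $H(V_k)\ne0$.

(b) By Theorem~\ref{th:cells}(d), the bracket in (\ref{eq:Vk}) depends only on the image of $vc$ in the quotient of $\cH_{\bO_k}/\cH_{\partial\OO_k}$ by its radical. The group $\Gamma$ acts on this quotient through a finite group.

(c) Let $X$ be an irreducible $V_k$-module in $KL_k$. We show that $H(X)\ne0$. The point $f$ of the associated variety gives a functional $\theta$ on $V_k$, equal to $1$ on the vacuum, such that $\theta(y_{-n}v)=\delta_{n,1}(f|y)\theta(v)$ for $y\in\fg$ and $n\ge1$. Let $\mathcal Y$ be the canonical intertwining operator from $X'\otimes X$ to $V_k\cong V_k'$, where primes denote contragredients. Let $E$ be the top of $X'$. The pairing $B(v',v)=\theta(\mathcal Y(v',z)v)$ on $E\otimes X$ is non-zero and satisfies
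\[
B(v',y_{-n}v)=\delta_{n,1}(f|y)B(v',v)-z^{-n}B(y_0v',v),\qquad n\ge1 .
\]
So the quotient of $E\otimes X\otimes\CC[z^{-1}]$ by these relations is not a torsion module. It is finitely generated over $\CC[z^{-1}]$, hence its fiber at $z^{-1}=0$ is non-zero. This says that $f$ lies in the associated variety of $X$, so $H(X)\ne0$.

The lisse algebra $H(V_k)$ has finitely many irreducible modules. By (\ref{eq:weights}) there are therefore finitely many such $X$. But if $V_k$ is not quasi-lisse, then it has infinitely many irreducible modules in $KL_k$, obtained from a parabolic Wakimoto realization \cite[\S1.5]{ADS}.
\end{proof}

\section{Rational $W$-algebras.}

\subsection{The main theorem.}
Recall that $V_k$ is quasi-lisse if its associated variety lies in the nilpotent cone. By \cite[Theorem 1.1]{ADS}, at a non-critical level this happens iff $\kappa=p/u>0$ is as follows:
\begin{center}
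\begin{tabular}{ll}
$A_n$: & $p\ge n+1$;\\
$B_n$: & $3(p-1)\ge2n$ if $pu$ is odd; $p>n$ and $p\ne2n-1$ if $pu$ is even;\\
$C_n$: & $p\ge\lceil n/2\rceil+1$ and $p\ne n$ if $u$ is odd; $p\ge n+2$ if $u$ is even;\\
$D_n$: & $p\ge2\lceil n/2\rceil$, or $p$ is even and $2n/3<p\le n-2$;\\
$E_6$: & $p=6,7$ or $p\ge9$;\\
$E_7$: & $p=6,8$ or $p\ge10$;\\
$E_8$: & $p=6$ or $p\ge9$;\\
$F_4$: & $p\ge5$, or $p=3$ and $u$ is odd;\\
$G_2$: & $p\ge2$ if $3\nmid u$; $p\ge4$ if $3\mid u$.
\end{tabular}
\end{center}

\begin{lemma}\label{lem:last}
Suppose that $\cW_k$ is lisse. Then $\kappa\in\QQ_{>0}$, and the orbit $\OO$ of Proposition~\ref{prop:quot} is distinguished. If the Zhu algebra of $\cW_k$ is semisimple, then $\OO=\OO_k=\OO_{k,f}$.
\end{lemma}

\begin{proof}
The first assertion follows from Corollary~\ref{cor:simple}. Let $g^s$ be given by (\ref{eq:gs}). By Proposition~\ref{prop:quot}, each $\chi[m^{g^s}]$ is a combination of the finitely many trace functions of irreducible $\cW_k$-modules. By (\ref{eq:mg}) and Proposition~\ref{prop:gs}(a), we can apply Proposition~\ref{prop:nec} to any linear combination of the $m^{g^s}$.

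If $\OO$ is not distinguished, there are infinitely many $s$ near $1$ that are pairwise non-conjugate in $\check G$. The corresponding restrictions $g^s|_J$ are non-zero eigenvectors of $R^W$ with distinct eigenvalues, so they are linearly independent. By Proposition~\ref{prop:nec}(a) and (\ref{eq:mg}), so are the $\chi[m^{g^s}]$. This is a contradiction.

Suppose that the Zhu algebra is semisimple. By Proposition~\ref{prop:nec}(b), the polynomials $\gamma\mapsto g^1(e^\gamma w(\delta)\psi_\xi)$ are bounded, hence constant. Since $g^1$ is $W$-invariant, this means that $g^1(\fm J)=0$. Now apply Proposition~\ref{prop:gs}(c).
\end{proof}

\begin{theorem}\label{th:main}
Let $\fg$ be a simple Lie algebra, $f\in\fg$ a nilpotent element, and $k\ne-h^\vee$ a complex number. The following are equivalent.
\begin{enumerate}
\item[(a)] $W_k(\fg,f)$ is strongly rational.
\item[(b)] $W_k(\fg,f)$ is lisse, $k+h^\vee\in\QQ_{>0}$, and $\OO_{k,f}=\OO_k$.
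\item[(c)] $k+h^\vee$ occurs in the above table, $\OO_{k,f}=\OO_k$, and no nilpotent $f'$ whose orbit is strictly larger than that of $f$ in the closure order satisfies $\OO_k\subset\bO_{k,f'}$.
\end{enumerate}
In this case $W_k(\fg,f)$ is the quantum Hamiltonian reduction of $V_k(\fg)$.
\end{theorem}

\begin{proof}
A strongly rational vertex algebra has a semisimple Zhu algebra. So (a) implies (b) by Lemma~\ref{lem:last}.

If $\OO_{k,f}=\OO_k$, then $\cW_k=H(V_k)$ by Proposition~\ref{prop:Vk}(a) and Corollary~\ref{cor:simple}. Assume (b). Then $Z=\bO_k$, so $\OO_k$ is distinguished by Lemma~\ref{lem:last}. Propositions~\ref{prop:Vk}(b) and \ref{prop:suf} now give (a).

By Proposition~\ref{prop:Vk}(a), the last condition in (c) says that the orbit of $f$ is maximal among the nilpotent orbits in the associated variety of $V_k$. If $V_k$ is quasi-lisse, this holds iff the variety meets the Slodowy slice only in $f$, that is, iff $H(V_k)$ is lisse. So (c) implies (b). Conversely, (b) implies that $V_k$ is quasi-lisse by Proposition~\ref{prop:Vk}(c), and hence it implies (c).
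\end{proof}

\begin{corollary}
\begin{enumerate}
\item[(a)] If $k$ is admissible, then $W_k(\fg,f)$ is strongly rational iff $(k,f)$ is exceptional, that is, iff $f$ lies in the dense orbit of the associated variety of $V_k(\fg)$.
\item[(b)] If $k$ is not admissible and $W_k(\fg,f)$ is strongly rational, then $p<h$ and $u<\ell h$, where $h$ is the Coxeter number and $\ell$ is the lacety of $\fg$. In particular, for each $\fg$ there are only finitely many such $W$-algebras.
\end{enumerate}
\end{corollary}

\begin{proof}
A level with $\kappa\in\QQ_{>0}$ is admissible iff $W_\rho$ is trivial, that is, iff $\OO_k$ is the principal orbit. In this case $\OO_k\subset\bO_{k,f}$ is equivalent to $\OO_k=\OO_{k,f}$, which gives (a). Otherwise $p<h$, and the equality of the two orbits requires $W_{\kappa x}\ne W^0$. Then $u/\ell\le u_\alpha\le\alpha(x)<h$ for some root $\alpha$.
\end{proof}

\begin{remark}
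Part (a) is Conjecture D of \cite{KW2} at admissible levels, with ``exceptional'' in the wider sense of \cite{A2} and ``semisimple'' read as strongly rational. Its ``if'' direction is the theorem of \cite{Mc}. We have not classified the lisse $W$-algebras that are not rational; Lemma~\ref{lem:last} gives only a necessary condition for them.
\end{remark}

\subsection{Example of $\fg=G_2$.}
The non-admissible levels in the table have $p=2,3$ with $3\nmid u$, or $p=4,5$ with $3\mid u$. In each case $W_\rho$ has order two, so $\OO_k$ is subregular. Thus $\OO_k\subset\bO_{k,f}$ iff $b(\OO_{k,f})\le1$, and the two orbits coincide iff $b(\OO_{k,f})=1$.

For principal $f$ we have $\sigma=\epsilon$, so $b(\OO_{k,f})$ is the number of positive roots $\alpha$ whose height is divisible by $u_\alpha$. The long roots have heights $1,4,5$, and the short roots have heights $1,2,3$. This number is therefore $6,2,3$ for $u=1,2,3$, it is $1$ for $u=4,5,6,9$, and it is $0$ otherwise.

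For $u=1,2,3$ we pass to subregular $f$. Then $W^0$ has type $A_1$, the group $W_{\kappa x}$ has type $G_2$, $A_1\times A_1$, $A_2$ respectively, and $b(\OO_{k,f})=1$. So the strongly rational $W$-algebras of $G_2$ are the exceptional ones and the following eleven:
\[
f\text{ subregular},\quad k+4=2,\ 3,\ \tfrac32,\ \tfrac43,\ \tfrac53;\qquad
f\text{ principal},\quad k+4=\tfrac34,\ \tfrac25,\ \tfrac35,\ \tfrac56,\ \tfrac49,\ \tfrac59 .
\]

\begin{thebibliography}{ACKLS}\small
\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.
\bibitem[A1]{A1} T. Arakawa, Representation theory of $W$-algebras, II, arXiv:0802.1564.
\bibitem[A2]{A2} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, IMRN (2015).
\bibitem[A3]{A3} T. Arakawa, Rationality of $W$-algebras: principal nilpotent cases, Ann. of Math. 182 (2015).
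\bibitem[A4]{A4} T. Arakawa, Chiral algebras of class $\mathcal S$ and Moore--Tachikawa varieties, arXiv:1811.01577.
\bibitem[ACK]{ACK} T. Arakawa, T. Creutzig, K. Kawasetsu, On lisse non-admissible minimal and principal $W$-algebras, preprint (2024).
\bibitem[ACKLS]{ACKLS} T. Arakawa, T. Creutzig, A. Kontrec, A. Linshaw, V. Sopin, Logarithmic minimal $W$-algebras of type $D$, arXiv:2612.15601.
\bibitem[AE]{AE} T. Arakawa, J. van Ekeren, Rationality and fusion rules of exceptional $W$-algebras, J. Eur. Math. Soc. 25 (2023).
\bibitem[AM]{AM} T. Arakawa, A. Moreau, Joseph ideals and lisse minimal $W$-algebras, J. Inst. Math. Jussieu 17 (2018).
\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, Perverse sheaves on affine flags and Langlands dual group, Israel J. Math. 170 (2009).
\bibitem[BV]{BV} D. Barbasch, D. Vogan, Primitive ideals and orbital integrals in complex classical groups, Math. Ann. 259 (1982); in complex exceptional groups, J. Algebra 80 (1983).
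\bibitem[B1]{B1} R. Bezrukavnikov, Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group, Israel J. Math. 170 (2009).
\bibitem[B2]{B2} R. Bezrukavnikov, On two geometric realizations of an affine Hecke algebra, Publ. Math. IHES 123 (2016).
\bibitem[BKK]{BKK} R. Bezrukavnikov, V. Kac, V. Krylov, Subregular nilpotent orbits and affine character formulas, arXiv:2209.08865.
\bibitem[Bu]{Bu} G. Buhl, A spanning set for VOA modules, J. Algebra 254 (2002).
\bibitem[DLM]{DLM} C. Dong, H. Li, G. Mason, Vertex operator algebras and associative algebras, J. Algebra 206 (1998).
\bibitem[F]{F} P. Fiebig, The combinatorics of category $\mathcal O$ over symmetrizable Kac--Moody algebras, Transform. Groups 11 (2006).
\bibitem[G]{G} N. Genra, Twisted Zhu algebras, arXiv:2409.09656.
\bibitem[GK]{GK} M. Gorelik, V. Kac, On simplicity of vacuum modules, Adv. Math. 211 (2007).
\bibitem[H]{H} R. Hotta, On Joseph's construction of Weyl group representations, T\^ohoku Math. J. 36 (1984).
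\bibitem[J]{J} A. Joseph, Goldie rank in the enveloping algebra of a semisimple Lie algebra I, II, J. Algebra 65 (1980).
\bibitem[KRW]{KRW} V. Kac, S.-S. Roan, M. Wakimoto, Quantum reduction for affine superalgebras, Comm. Math. Phys. 241 (2003).
\bibitem[KW1]{KW1} V. Kac, M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, Adv. Math. 185 (2004).
\bibitem[KW2]{KW2} V. Kac, M. Wakimoto, On rationality of $W$-algebras, Transform. Groups 13 (2008).
\bibitem[KW3]{KW3} V. Kac, M. Wakimoto, On modular invariance of quantum affine $W$-algebras, arXiv:2409.18765.
\bibitem[KT]{KT} M. Kashiwara, T. Tanisaki, Characters of irreducible modules with non-critical highest weights over affine Lie algebras, in: Representations and quantizations (Shanghai, 1998), 2000.
\bibitem[Ka]{Ka} S. Kato, An algebraic study of extension algebras, Amer. J. Math. 139 (2017).
\bibitem[Kw]{Kw} K. Kawasetsu, $W$-algebras with non-admissible levels and the Deligne exceptional series, IMRN (2018).
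\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra 96 (1994).
\bibitem[L]{L} G. Lusztig, Cells in affine Weyl groups II, J. Algebra 109 (1987); III, IV, J. Fac. Sci. Univ. Tokyo 34 (1987), 36 (1989).
\bibitem[LX]{LX} G. Lusztig, N. Xi, Canonical left cells in affine Weyl groups, Adv. Math. 72 (1988).
\bibitem[Ma]{Ma} H. Matumoto, Whittaker modules associated with highest weight modules, Duke Math. J. 60 (1990).
\bibitem[Mc]{Mc} R. McRae, On rationality for $C_2$-cofinite vertex operator algebras, arXiv:2108.01898.
\bibitem[P]{P} A. Premet, Enveloping algebras of Slodowy slices and the Joseph ideal, J. Eur. Math. Soc. 9 (2007).
\bibitem[SYZ1]{SYZ1} P. Shan, W. Yan, Q. Zhao, Cyclotomic level maps and associated varieties of simple affine vertex algebras, arXiv:2507.09254.
\bibitem[SYZ2]{SYZ2} P. Shan, W. Yan, Q. Zhao, Associated varieties of simple affine vertex algebras at rational levels, arXiv:2606.08990.
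\bibitem[WY]{WY} H. Wang, J. Yang, Equivalence between rationality and modular invariance under $C_2$-cofiniteness, arXiv:2610.36565.
\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996).
\end{thebibliography}
\end{document}
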